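\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Unbounded overlap in edge unfoldings]{Unbounded overlap in edge unfoldings\\ of convex polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The thickness of an unfolding is the largest number of layers that it places over one point of the plane. For every positive integer $t$ we construct a convex polyhedron, with at most $4\cdot 3456^{t-1}$ vertices, all of whose edge unfoldings have thickness at least $t$. So D\"urer's conjecture cannot be made true by tolerating any fixed number of overlapping layers. The proof rests on a form of Tarasov's obstruction for almost flat convex caps which survives the insertion of new vertices near the edges, and can therefore be iterated.
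\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper a \emph{convex polyhedron} $K$ is the surface of a three-dimensional convex polytope. When $K$ is cut open along a spanning tree of its edges it becomes a flat disk, which may be laid out in the plane face by face. The resulting map is an \emph{edge unfolding} of $K$. Following Akitaya et al.\ \cite{akitaya}, its \emph{thickness} is the largest number of interior points of the disk which have the same image. D\"urer's conjecture \cite{do} predicts that the tree can always be chosen so that no overlap occurs, which would give thickness $1$. Barvinok and Ghomi \cite{bg}, building on work of Tarasov \cite{tarasov}, refuted an intrinsic variant in which the edges are replaced by another network of geodesics, and asked whether the same obstruction can be realized by true edges. We show that it can, and moreover that it can be compounded without limit:

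\begin{thm}\label{thm:main}
For every integer $t\geq 1$ there exists a convex polyhedron with at most $4\cdot 3456^{t-1}$ vertices such that every one of its edge unfoldings has thickness at least $t$.
\end{thm}

The case $t=2$ contradicts D\"urer's conjecture. The general case says that the conjecture does not hold even up to a bounded error: for some polyhedra with $n$ vertices the best edge unfolding still piles up $\Omega(\log n)$ faces. Nor does it help to allow, in addition, several pieces and some cuts across faces, or to prescribe the approximate shape of the polyhedron:

\begin{thm}\label{thm:pieces}
Let $K_0$ be a convex polyhedron with $n$ vertices, and $k,t\geq 1$ be integers. Arbitrarily close to $K_0$ there is a convex polyhedron $K$, with at most $n+1+32k\cdot 3456^{t-1}$ vertices, which has the following property. Suppose that $K$ is cut along finitely many line segments into at most $k$ pieces, that the cuts enter the interiors of at most $k$ faces, and that each piece is mapped into the plane by a local isometry. Then one of these maps has thickness at least $t$.
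\end{thm}

The closest earlier result on thickness is \cite[Thm.~4]{akitaya}, which gives a convex polyhedron having \emph{one} edge unfolding of thickness at least $t$. There each new overlap is nested inside the region where the previous one occurs, and we borrow that idea. We also use Tarasov's description of the gap which opens along a cut in an almost flat cap \cite{tarasov}, in the form developed in \cite{bg}, and the cycle counting argument of Bern et al.\ \cite{bern}.

Our polyhedron is a regular tetrahedron with a flat convex cap attached to each face, and the caps are built by induction on $t$. In Section \ref{sec:caps} we group caps into clusters, so that no spanning tree can evade all of them. In Section \ref{sec:flat} we compute the unfolding of an almost flat cap to first order. Section \ref{sec:mono} contains the inductive step: a cap which violates a strong version of Tarasov's monotonicity condition raises the unavoidable thickness by one. Such a cap is constructed in Section \ref{sec:gadget}, and the theorems are proved in Section \ref{sec:proof}.

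Three things are needed beyond the works just cited. First, the obstruction has to be carried by true edges. We obtain it from a parity argument, in place of the spirals of \cite{tarasov,bg}, on a triangulation which lifts to a convex cap by construction. Second, since the cuts are not ours to choose, the place where the first overlap occurs is unknown, and smaller caps must be planted at every possible place. Third, the planted caps bring new edges, along which the cuts might escape the very overlap that was supposed to cover them. We arrange that the only new possibility is a detour around an acute angle, and show that such detours never help. All arguments can be checked by hand.

The unfolding problem goes back to drawings of D\"urer \cite{durer}, and was put in mathematical form by Shephard \cite{shephard}; see also Gr\"unbaum \cite{grunbaum}, and \cite{do} for a survey. Overlap can always be avoided if arbitrary cuts are allowed \cite{ao}, or if the polyhedron is first stretched by a suitable affine map \cite{ghomi}. Sufficiently flat caps with acute triangular faces have edge unfoldings without overlap as well \cite{orourke}. In the other direction, Benton and O'Rourke \cite{benton} found convex polyhedra for which almost all edge unfoldings overlap.

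\section{Thick Convex Caps}\label{sec:caps}

Let $\Delta$ be a triangle, whose plane we identify with $\R^2$. A \emph{cap} over $\Delta$ is the graph of a concave piecewise linear function $f\colon\Delta\to\R$ which vanishes on the boundary of $\Delta$. We allow $f=0$. The vertices of $\Delta$ are the \emph{roots} of the cap, and its other vertices are \emph{interior}. We use the same names for vertices, edges, and faces as for their projections into $\R^2$. The \emph{slope} of the cap is the maximum of $|\nabla f|$.

For an interior vertex $p$, let $\partial f(p)$ be the convex hull of the gradients of $f$ on the faces at $p$. The \emph{weight} $w_p>0$ is the area of $\partial f(p)$. The \emph{curvature} $\kappa_p$ is $2\pi$ minus the total angle of the cap at $p$. It equals the area of the spherical image of $p$, so
\begin{equation}\label{eq:kappa}
\kappa_p=\int_{\partial f(p)}(1+|\xi|^2)^{-3/2}\,d\xi .
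\end{equation}
In particular the total curvature of a cap is less than $2\pi$.

Suppose that a triangular face of a cap, or of a convex polyhedron, is replaced by a cap over that face. If the slope of the latter is small enough, the dihedral angles along the old edges stay below $\pi$. So the result is again a cap, or a convex polyhedron, and it retains all the old edges. We call this operation \emph{attaching} a cap. When the attached cap is a pyramid we speak of \emph{stacking} a vertex, whose projection may be any given interior point of the face. As the slope of an attached cap tends to $0$, the gradients on the new faces converge to the gradient on the old face. Hence \emph{the weights and curvatures of the new vertices tend to $0$, and those of the old vertices tend to their former values}.

A \emph{cut forest} of a cap assigns to each interior vertex $z$ an adjacent vertex $z^*$, its \emph{parent}, in such a way that every path $z,z^*,z^{**},\dots$ ends at a root. We call $z$ a \emph{child} of $z^*$. If the path from $p$ contains $z$ we write $p\succeq z$, and if also $p\neq z$ we write $p\succ z$ and call $p$ a \emph{descendant} of $z$. Cutting the edges $zz^*$ leaves a flat disk, whose unfolding is unique up to an isometry of the plane. We say that some faces \emph{overlap} if the images of their interiors have a common point.

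A cap is \emph{$t$-thick} if, for every cut forest, it has $t$ faces which overlap. A pair $(t,N)$ is \emph{attainable} if every triangle whose angles are sufficiently close to $\pi/3$ carries $t$-thick caps of arbitrarily small slope with at most $N$ interior vertices. Taking $f=0$ shows that $(1,0)$ is attainable.

A spanning tree of a polyhedron need not induce a cut forest on an attached cap, since it may join two of the roots through the cap. To deal with this, define a \emph{$t$-cluster} to be a nonempty family of attached $t$-thick caps, with disjoint interiors, which has at least as many members as it has distinct roots. The next lemma is the counting argument used in \cite{bern,bg}.

\begin{lem}\label{lem:cluster}
Let $X$ be a set of edges of a $t$-cluster which contains no cycle, and joins every interior vertex of each member to a root of that member. Then the interior edges of some member which belong to $X$ form a cut forest of that member. In particular, if a convex polyhedron or a cap contains a $t$-cluster, and is unfolded along a spanning tree or a cut forest respectively, then $t$ faces of the cluster overlap.
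\end{lem}

\begin{proof}
Suppose that in every member some path of interior edges in $X$ joins two roots. Choose these paths minimal, so that they are disjoint except for their ends. There are at least as many paths as roots, so their union contains a cycle, which is impossible. Hence some member has no such path. Each of its interior vertices is then joined to exactly one of its roots, by a unique path, and we obtain a cut forest. For the last statement, let $X$ consist of the cut edges in the cluster, and note that the given unfolding restricts to an unfolding of this member.
\end{proof}

\begin{lem}\label{lem:plant}
Suppose that $(t,N)$ is attainable. Let $\Delta$ be any triangle, $o_1,\dots,o_l$ be distinct interior points of $\Delta$, and $\epsilon>0$. Then $\Delta$ carries caps of arbitrarily small slope, with at most $l(15+16N)$ interior vertices, which contain $l$ disjoint $t$-clusters, the $j$th of them within distance $\epsilon$ of $o_j$.
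\end{lem}

\begin{proof}
Place a tiny equilateral triangle around each $o_j$, and divide it into $16$ congruent equilateral triangles with $15$ vertices in all. We may assume that the closed circumdisk of each of these $16l$ small triangles lies in the interior of $\Delta$, and contains none of the $15l$ vertices except its own three. Lift these vertices to the graph of $h(x):=1-\lambda|x|^2$, where $\lambda>0$ is so small that $h>0$ on $\Delta$. The plane of a lifted small triangle lies strictly above the graph of $h$ outside the circumdisk. So it lies strictly above all the other lifted vertices and the vertices of $\Delta$. Thus the convex hull of $\Delta$ and the lifted vertices yields a cap of which all the lifted small triangles are faces. After multiplying the heights by a small factor, these faces are as nearly equilateral as we wish. Attach to each of them a $t$-thick cap of small slope with at most $N$ interior vertices. Near each $o_j$ we obtain $16$ caps with $15$ roots.
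\end{proof}

\section{Edge Unfoldings of Almost Flat Convex Caps}\label{sec:flat}

Fix a cap over $\Delta$, a cut forest, and an unfolding. For each face $\Phi$ let $\psi_\Phi\colon\R^2\to\R^2$ be the affine map which lifts a point vertically to the plane of $\Phi$, and then applies the isometry by which $\Phi$ is unfolded. Let $J$ be the counterclockwise rotation by $\pi/2$. The following estimate is a version of \cite[Lem.~1]{tarasov} and \cite[Lem.~4.2]{bg}; see also \cite{orourke-add}. We include a proof because we need an error term which is independent of the sizes and shapes of the faces.

\begin{prop}\label{prop:flat}
Suppose that the cap has at most $N$ interior vertices and slope at most $\eta\leq 1$. Then the unfolding may be positioned so that the following hold, with constants depending only on $N$ and $\Delta$.
\begin{enumerate}
\item[(i)] Each $\psi_\Phi$ has linear part $I+O(\eta^2)$, and $\psi_\Phi(x)=x+O(\eta^2)$ for $x\in\Delta$.
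\item[(ii)] If $L$ and $R$ are the faces to the left and right of a cut edge directed from $z$ to $z^*$, and $x$ is a point of this edge, then
\[
\psi_L(x)-\psi_R(x)=\sum_{p\succeq z}\kappa_p\,J(x-p)+O(\eta^4).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that all $\psi_\Phi$ preserve orientation. If $\xi$ is the gradient on $\Phi$, the linear part of $\psi_\Phi$ is $Q_\Phi(I+\xi\xi^T)^{1/2}=Q_\Phi+O(\eta^2)$ for a rotation $Q_\Phi$. When two faces share an uncut edge, their maps agree on that edge, so their rotations differ by $O(\eta^2)$. Position the unfolding so that for one face $Q_\Phi=I$ and $\psi_\Phi$ fixes a point of $\Phi$. Every face is reached from this one across at most $2N$ uncut edges, and (i) follows.

Let $H_z$ be the orientation preserving isometry with $\psi_L=H_z\circ\psi_R$ on $zz^*$. Go counterclockwise around $z$ from $L$ to $R$. On the way we cross the edges coming from the children $z_1,\dots,z_j$ of $z$, each from left to right. Keep the image of $L$ fixed, and close these cuts one after another. This moves the image of $R$ by $H_{z_1}\cdots H_{z_j}$, and arranges the faces at $z$ in a fan of angle $2\pi-\kappa_z$ about $\psi_L(z)$. Therefore
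\[
H_z=\rho_z H_{z_1}\cdots H_{z_j},
\]
where $\rho_z$ is the counterclockwise rotation by $\kappa_z$ about $\psi_L(z)$. By \eqref{eq:kappa}, $\kappa_z=O(\eta^2)$. So (i) gives $\rho_z(y)=y+\kappa_zJ(y-z)+O(\eta^4)$ for bounded $y$. By induction $H_z$ is a product of the rotations $\rho_p$ with $p\succeq z$, one for each $p$. Hence
\[
H_z(y)=y+\sum_{p\succeq z}\kappa_pJ(y-p)+O(\eta^4).
\]
Setting $y:=\psi_R(x)=x+O(\eta^2)$ yields (ii).
\end{proof}

\section{Monotonicity with Detours}\label{sec:mono}

In this section $C$ is a cap over $\Delta$ with triangular faces, and $G$ is the corresponding triangulation of $\Delta$. All lengths and angles are measured in the plane.

\subsection{Markings and routings}
A \emph{marking} of $C$ is a set of acute angles of faces of $G$ such that their sides are interior edges, and no edge is a side of two of them. These angles and their sides are called \emph{marked}. Note that a face has at most one marked angle.

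A \emph{routing} consists of a cut forest of $C$ together with a path from each interior vertex $z$ to $z^*$, called the \emph{step} of $z$. A step is either \emph{direct}, that is, the edge $z\to z^*$, or a \emph{detour} $z\to a\to z^*$, where $zaz^*$ is a face whose angle at $a$ is marked. A detour passes $a$ without stopping: it continues to $z^*$ whatever the parent of $a$ may be.

Concatenating steps gives a walk from each interior vertex $p$ to a root. For an edge $e$ with unit direction $\tau$, let $n_p(e)$ be the number of times this walk traverses $e$ in the direction $\tau$, minus the number of times it does so in the opposite direction. The \emph{gap} along $e$ is the affine function
\[
g_e(x):=\sum_p w_p\,n_p(e)\,\ip{x-p}{\tau},\qquad x\in e .
\]
It does not depend on the choice of $\tau$. A routing is \emph{monotone} if $g_e\geq0$ on every marked edge $e$. For a monotone routing without detours, evaluating the gap at $z$ gives
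\begin{equation}\label{eq:mono}
\sum_{p\succ z}w_p\ip{p-z}{z^*-z}\leq 0\qquad\text{whenever $zz^*$ is marked}.
\end{equation}
This is Tarasov's condition \cite{tarasov,bg}, imposed on the marked edges only.

\begin{lem}\label{lem:detour}
If $C$ has a monotone routing, then it has one without detours.
\end{lem}

\begin{proof}
Take a monotone routing with the least number of detours, and suppose that $b\to a\to c$ is one of them. No other detour uses $ab$ or $ac$, because these edges belong to no other marked angle, and $b$, $c$ cannot be parents of each other. So the only other steps which could use these edges are the direct steps $a\to c$, $c\to a$, and $a\to b$.

If $a\to c$ or $c\to a$ is a direct step, then $a$ is not a descendant of $b$, and we replace the step of $b$ by the direct step $b\to a$. If $a\to b$ is a direct step, we replace the steps of $a$ and $b$ by the direct steps $a\to c$ and $b\to a$. In each case we get a routing with fewer detours, in which every walk is the same as before, up to the deletion of an edge followed by its reverse. So the gaps are unchanged, a contradiction.

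Hence the detour is the only step which uses $ab$ or $ac$. Set
\[
W:=\sum_{p\succeq b}w_p,\qquad M:=\sum_{p\succeq b}w_p(b-p).
\]
The inequalities $g_{ab}(b)\geq0$ and $g_{ac}(a)\geq0$ read
\[
\ip{M}{a-b}\geq0,\qquad \ip{M}{c-a}\geq W\ip{b-a}{c-a}.
\]
The last quantity is positive since the angle at $a$ is acute. Adding, we find $\ip{M}{c-b}>0$. Now replace the detour by the direct step $b\to c$. The gaps along $ab$ and $ac$ become zero. The gap along $bc$ increases by $\ip{M+W(x-b)}{c-b}/|c-b|>0$, and the other gaps stay the same. Again we have a monotone routing with fewer detours.
\end{proof}

\subsection{Adding a layer}
The rest of this section proves the inductive step.

\begin{thm}\label{thm:step}
Suppose that $(t,N)$ is attainable, and that $C$ has $n$ interior vertices and a marking by $k$ angles which admits no monotone routing. Then $\Delta$ carries $(t+1)$-thick caps of arbitrarily small slope with at most
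\[
n+k+4k(15+16N)
\]
interior vertices.
\end{thm}

\begin{proof}
In each routing some gap is negative at an end of a marked edge, and there are only finitely many routings. So we may choose two interior points on each of the $2k$ marked edges, which we call \emph{sites}, and a number $\delta>0$, such that every routing satisfies
\begin{equation}\label{eq:site}
g_e(m)\leq-\delta\quad\text{for some marked edge $e$ and site $m\in e$}.
\end{equation}
Below $\beta>0$ is small, and the implied constants depend only on $N$, $C$, the marking, and the sites.

\smallskip
\emph{The new cap.} Multiply the heights of $C$ by $\beta$. In each face $abc$ with a marked angle at $a$, stack a vertex $a'$ with $|a'-a|<\beta^4$. We call the new faces $aa'b$ and $aa'c$ \emph{slivers}, and their union a \emph{dart}. The faces $a'bc$, and the faces of $G$ with no marked angle, are called \emph{broad}. Each marked edge is a side of exactly one sliver, and that sliver lies within distance $\beta^4$ of it. Using Lemma \ref{lem:plant}, attach to each sliver a cap with two $t$-clusters, which project to within distance $\beta^4$ of the two sites on its marked edge.

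The resulting cap $C'$ has at most the stated number of interior vertices. Making all these attachments with sufficiently small slopes, and using \eqref{eq:kappa}, we may assume that $C'$ has slope $O(\beta)$, and that its curvatures satisfy
\begin{equation}\label{eq:curv}
\kappa_p=
\begin{cases}
\beta^2w_p+O(\beta^4) & \text{if $p$ is a vertex of $G$},\\
O(\beta^4) & \text{otherwise},
\end{cases}
\end{equation}
where $w_p$ still denotes the weight in $C$. We claim that $C'$ is $(t+1)$-thick when $\beta$ is small. Fix a cut forest $F$ of $C'$, and position the unfolding as in Proposition \ref{prop:flat}.

\smallskip
\emph{The induced routing.} From an interior vertex $z$ of $G$, follow $F$ until the next vertex of $G$, and take this to be the parent of $z$. The path just followed is either an edge of $G$, or runs inside the dart of a face $abc$ and joins two of the vertices $a$, $b$, $c$. If it runs inside a dart and joins $b$ and $c$, let the step of $z$ be the detour through $a$. In all other cases let the step be direct. This defines a routing of $C$. Choose $e$ and $m$ for it by \eqref{eq:site}, let $\tau$ be a unit direction of $e$, and set $\nu:=J\tau$.

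There are two broad faces $\Phi_+$ and $\Phi_-$ next to $m$, one on each side of $e$. For points $x$ in a neighborhood of $m$ which does not depend on $\beta$,
\begin{equation}\label{eq:broad}
\pm\ip{x-m}{\nu}>\beta^4\quad\Longrightarrow\quad \text{$x$ is an interior point of $\Phi_\pm$}.
\end{equation}
Let $\sigma$ be a segment of length $4\beta^4$ perpendicular to $e$, whose midpoint lies on $e$ within distance $\beta^4$ of $m$, and which misses the vertices of $C'$. It runs from $\Phi_-$ to $\Phi_+$. For each interior vertex $p$ of $C'$, let $n'_p$ be the algebraic number of times that the path of $F$ from $p$ to its root crosses $\sigma$, crossings in the direction of $\tau$ being positive. Then
\begin{equation}\label{eq:count}
n'_p=n_p(e)\quad\text{for every interior vertex $p$ of $G$}.
\end{equation}
To see this, write $e=ab$, where $abc$ is the face whose marked angle at $a$ has $e$ as a side. The segment $\sigma$ meets no edge of $G$ other than $e$, and no dart other than that of $abc$. It divides this dart into two parts, one containing $b$ and the other containing $a$ and $c$. So the algebraic number of crossings of a path in the dart depends only on its ends, and agrees with that of the corresponding step. Summing over the steps gives \eqref{eq:count}.

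\smallskip
\emph{The displacement of the broad faces.} Write $\psi_\pm:=\psi_{\Phi_\pm}$. As we move along $\sigma$ from $\Phi_-$ to $\Phi_+$, the image point travels a total distance $O(\beta^4)$ inside the faces, and jumps at the edges of $F$. An edge which crosses $\sigma$ positively is passed from right to left, and one which crosses negatively is passed from left to right. The number of these edges is bounded. So Proposition \ref{prop:flat} gives
\[
\psi_+(m)-\psi_-(m)=\sum_p\kappa_p\,n'_p\,J(m-p)+O(\beta^4).
\]
Take the inner product with $\nu=J\tau$. By \eqref{eq:curv}, \eqref{eq:count}, and \eqref{eq:site},
\begin{equation}\label{eq:close}
\ip{\psi_+(m)-\psi_-(m)}{\nu}=\beta^2g_e(m)+O(\beta^4)\leq-\delta\beta^2+O(\beta^4).
\end{equation}

\smallskip
\emph{The extra layer.} By Lemma \ref{lem:cluster}, $t$ faces of the cluster at $m$ overlap at some point $y$. By Proposition \ref{prop:flat}(i), $y=m+O(\beta^2)$, and the points $y_\pm:=\psi_\pm^{-1}(y)$ satisfy
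\[
y_\pm-m=y-\psi_\pm(m)+O(\beta^4)=O(\beta^2).
\]
Together with \eqref{eq:close}, this shows that for small $\beta$
\[
\ip{y_+-m}{\nu}-\ip{y_--m}{\nu}\geq\delta\beta^2-O(\beta^4)>2\beta^4 .
\]
So for at least one choice of sign, $\pm\ip{y_\pm-m}{\nu}>\beta^4$. By \eqref{eq:broad}, $y$ is then the image of an interior point of $\Phi_\pm$. This face does not belong to the cluster, so $t+1$ faces overlap at $y$. The bound on $\beta$ does not depend on $F$, and the claim follows.
\end{proof}

\section{A Marked Cap with No Monotone Routing}\label{sec:gadget}

It remains to supply the cap required in Theorem \ref{thm:step}.

\begin{thm}\label{thm:gadget}
Every triangle whose angles are sufficiently close to $\pi/3$ carries a cap with triangular faces, $54$ interior vertices, and a marking by $54$ angles which admits no monotone routing.
\end{thm}

It is enough to treat one equilateral triangle. Indeed, an affine map of the plane carries caps to caps, and multiplies all weights by the same factor. If the map is close to a similarity, then the marked angles remain acute, and each of the finitely many routings retains a negative value of a gap.

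\subsection{Vertices and weights}
Take indices modulo $3$. Let $R_i$ be the point at distance $1$ from the origin in the direction $10^\circ+120^\circ i$, and $x_i$ be the point at distance $1/100$ in the direction $120^\circ i$. Raising the $x_i$ to height $1$ and taking the convex hull gives a cap over $R_0R_1R_2$, with faces
\[
x_0x_1x_2,\qquad x_iR_{i-1}R_i,\qquad x_ix_{i+1}R_i .
\]
We will stack $17$ vertices in the face $x_0R_2R_0$, and do the same in the other faces $x_iR_{i-1}R_i$ after rotating by $120^\circ i$.

Set $v:=x_0$. The edges from $v$ to $x_2$, $R_2$, $R_0$, $x_1$ have directions $-150^\circ$, $-110^\circ$, $10^\circ$, $150^\circ$, up to errors of less than $1^\circ$. Let $\Sigma$ be the open sector with apex $v$ formed by the directions between $-75^\circ$ and $-65^\circ$. Then
\begin{enumerate}
\item[(A)] each direction in $\Sigma$ makes an acute angle with every other direction in $\Sigma$, and with the edges from $v$ to $x_2$, $R_2$, and $R_0$.
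\end{enumerate}
Stack $y_1$ in $vR_2R_0$, then $y_2$ in $vy_1R_0$, and then $y_3$ in $vy_2R_0$, choosing all three points in $\Sigma$. This creates the faces $vy_1y_2$ and $vy_2y_3$. In each of these two faces, say $vrr'$, we now stack seven vertices, which we call a \emph{fork}.

First stack a vertex $u$ in $vrr'$, very close to $v$. Then, for each $s\in\{r,r'\}$, stack three vertices as follows.
\begin{itemize}
\item Stack $a_s$ in $vus$, very close to the midpoint of $vs$. The angle $va_ss$ is then obtuse.
\item Stack $b_s$ in $va_ss$, very close to $a_s$, with $|b_s-s|=|a_s-s|$. This is possible because the angle at $a_s$ is obtuse.
\item Stack $q_s$ in $va_sb_s$, very close to the midpoint of $a_sb_s$.
\end{itemize}
Set $T_s:=\{a_s,b_s,q_s\}$. If the points are chosen close enough, in the order given, then:
\begin{enumerate}
\item[(B)] any two points of $T_r\cup T_{r'}\cup\{y_1,y_2,y_3\}$ subtend an acute angle at $u$;
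\item[(C)] any two of the points $v$, $u$, $a_s$, $b_s$ subtend an acute angle at $s$;
\item[(D)] if $z\in\{a_s,b_s\}$ and $p\in T_s\setminus\{z\}$, then the angle $pzs$ is acute.
\end{enumerate}
Here a zero angle counts as acute. Property (B) holds because the points in question are seen from $u$ in nearly the directions of $\Sigma$. Property (C) holds because the four points lie in the triangle $vus$, whose angle at $s$ is small. Property (D) holds because the base angles of the isosceles triangle $a_sb_ss$ are acute, and $q_s$ is close to the midpoint of its base.

The neighbors of $u$ are $v$, $r$, $r'$, $a_r$, $a_{r'}$. The edges which leave $T_s$ are $a_su$, $a_ss$, $b_ss$, and three edges to $v$. Let $Z$ be the set of the $17$ vertices stacked in $vR_2R_0$. All of them lie in $\Sigma$ and are adjacent to $v$, and their only other neighbors outside $Z$ are roots. The whole cap has $3+3\cdot17=54$ interior vertices.

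Having fixed the positions, we choose the heights. Give \emph{level} $0$ to the $x_i$, level $1$ to the $y_j$ and their rotated copies, and level $2$ to the vertices of the forks. Stack the vertices of level $1$ very low, and then those of level $2$ much lower still. As noted in Section \ref{sec:caps}, we can thus ensure that, for $j=0,1$, the total weight of the vertices of level greater than $j$ is less than $\epsilon$ times the weight of any vertex of level $j$. Here $\epsilon>0$ is chosen so that, among the finitely many numbers $\ip{p-z}{z'-z}$ formed from three vertices, every positive one exceeds $\epsilon$ times the absolute value of any other.

\subsection{The marking}
There are $21$ edges at $v=x_0$. Omit $vx_1$, and list the other twenty counterclockwise: first $vx_2$ and $vR_2$, then the $17$ edges to $Z$, and last $vR_0$. Mark the angle between the first and second, between the third and fourth, and so on. The first of these ten angles is about $40^\circ$, and the others are acute by (A). Do the same at $x_1$ and $x_2$. Then each edge at each $x_i$ is a side of exactly one marked angle; the edge $x_ix_{i+1}$ is marked from $x_{i+1}$.

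In each of the six forks, and for each $s\in\{r,r'\}$, mark also the angle at $u$ of the face $ua_ss$, and the angle at $s$ of the face $a_sb_ss$. These are acute by (B) and (C). Their sides
\[
ua_s,\qquad us,\qquad sa_s,\qquad sb_s
\]
are all distinct, and are not incident to any $x_i$. So we have a marking, with $30+24=54$ angles.

\subsection{Main properties}
Suppose, for a contradiction, that there is a monotone routing. By Lemma \ref{lem:detour} we may assume that it has no detours, so it is a cut forest satisfying \eqref{eq:mono}. We say that $p$ is \emph{ahead} of $z$ if $\ip{p-z}{z^*-z}>0$.

\begin{lem}\label{lem:ahead}
If $zz^*$ is marked and $z$ has descendants, then its descendants of lowest level are not all ahead of $z$.
\end{lem}

\begin{proof}
Otherwise these descendants contribute positive terms to the sum in \eqref{eq:mono}. By the choice of $\epsilon$, any one of these terms outweighs all the terms of higher level together. So the sum is positive.
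\end{proof}

\begin{lem}\label{lem:child}
Each $x_i$ has a child.
\end{lem}

\begin{proof}
Suppose that $v=x_0$ has no child; the other cases are the same. Then no path of the forest enters $Z$, except possibly the one which starts at $v$. One of the two forks in $Z$ does not contain $v^*$. Consider that fork, and let $vrr'$ be the triangle containing it. No edge of the forest joins it to $v$.

First, $v$ is not a descendant of $u$. For otherwise the path from $v$ would enter the fork from some $s\in\{r,r'\}$, along one of the marked edges $su$, $sa_s$, $sb_s$. Then $v$ would be the only descendant of $s$ of level $0$, and by (C) it would be ahead of $s$. This contradicts Lemma \ref{lem:ahead}.

Next, the edge $ua_s$ belongs to the forest for each $s\in\{r,r'\}$. Suppose not. Then every edge of the forest between $T_s$ and its complement is incident to $s$. So the path from $q_s$ leaves $T_s$ along a marked edge $zs$, with $z\in\{a_s,b_s\}$ and $z^*=s$. Since $s$ is not a descendant of $z$, all descendants of $z$ lie in $T_s$. They include $q_s$, and by (D) they are all ahead of $z$. Again this contradicts Lemma \ref{lem:ahead}.

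Thus both $ua_r$ and $ua_{r'}$ belong to the forest, and so $u$ has a child. Since $u^*\neq v$, we have $u^*\in\{r,r',a_r,a_{r'}\}$, and $uu^*$ is marked. The descendants of $u$ lie in $Z$. If one of them is outside the fork, then so is $r$ or $r'$ a descendant of $u$, and the descendants of lowest level are among $y_1$, $y_2$, $y_3$. Otherwise all descendants lie in $T_r\cup T_{r'}$. In either case those of lowest level are ahead of $u$ by (B), which contradicts Lemma \ref{lem:ahead} once more.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gadget}}
Call $x_i$ \emph{free} if it has no child of level $0$.

Suppose that $x_0$ is free. By Lemma \ref{lem:child} it has descendants, and they all lie in $Z\subset\Sigma$. Every edge at $x_0$ is marked. If the parent of $x_0$ were any vertex other than $x_1$, then by (A) all its descendants would be ahead of it. So $x_0^*=x_1$ by Lemma \ref{lem:ahead}. In the same way, $x_i^*=x_{i+1}$ whenever $x_i$ is free.

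Suppose next that $x_i$ is not free, and has the child $x_j$. Then its parent is not of level $0$. For the parent would have to be the third vertex of the equilateral triangle $x_0x_1x_2$. Then $x_j$ would be the only descendant of $x_i$ of level $0$, and it would be ahead of $x_i$, contrary to Lemma \ref{lem:ahead}.

Consequently $x_{i+1}$ has a child of level $0$ exactly when $x_i$ is free. In other words, $x_{i+1}$ is free if and only if $x_i$ is not. This cannot hold for all three indices, since $3$ is odd. So there is no monotone routing. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:pieces}}\label{sec:proof}

Theorems \ref{thm:step} and \ref{thm:gadget} show that if $(t,N)$ is attainable, then so is $(t+1,N')$, where
\[
N'=54+54+216(15+16N)\leq 3456(N+1)-1 .
\]
Since $(1,0)$ is attainable, it follows by induction that
\begin{equation}\label{eq:attain}
(t,\,3456^{t-1}-1)\ \text{ is attainable for every $t\geq1$}.
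\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:attain} we may attach to each face of a regular tetrahedron a $t$-thick cap with at most $3456^{t-1}-1$ interior vertices. The resulting convex polyhedron has at most $4\cdot3456^{t-1}$ vertices. The four caps have four roots in all, so they form a $t$-cluster. By Lemma \ref{lem:cluster}, every edge unfolding has $t$ faces which overlap.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pieces}]
Erect a very low pyramid on a face of $K_0$, so that there is a triangular face. By Lemma \ref{lem:plant} and \eqref{eq:attain}, we may attach to this face a cap of arbitrarily small slope which contains $2k$ disjoint $t$-clusters, and has at most $32k\cdot3456^{t-1}$ interior vertices. Call the result $K$, and let it be cut and mapped into the plane as in the statement.

At most $k$ clusters have a face whose interior is entered by the cuts. At most $k-1$ clusters contain a simple closed curve of cuts, since $k$ disjoint such curves would produce $k+1$ pieces. So some cluster has neither. Let $X$ be the set of its edges which are cut along their entire length. Then $X$ has no cycle. Furthermore, two faces of the cluster which share an edge not in $X$ belong to the same piece, and are laid out side by side along that edge.

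Suppose that some interior vertex of a member of the cluster is not joined by $X$ to a root of that member. Then its component is a tree in the interior of that member. A loop running closely around this tree crosses only edges which are not in $X$, so the faces along it close up in the plane. But the holonomy of this loop is a rotation through the total curvature of the tree, which lies strictly between $0$ and $2\pi$. This is a contradiction. Thus Lemma \ref{lem:cluster} applies, and $X$ induces a cut forest on some member. The faces of that member belong to one piece, and $t$ of them overlap.
\end{proof}

\begin{note}
Let $\theta(n)$ be the least number such that every convex polyhedron with at most $n$ vertices has an edge unfolding of thickness at most $\theta(n)$. Theorem \ref{thm:main} gives $\theta(n)>\log(n/4)/\log 3456$, and we have not tried to optimize the constant. We have no matching upper bound: the only one we know is the linear bound which comes from counting faces. Our construction multiplies the number of vertices at each stage, because it must prepare for every site where the next overlap might occur. It would be interesting to know whether this is unavoidable, that is, whether $\theta(n)=O(\log n)$.
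\end{note}

\end{document}
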